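\documentclass[12pt]{amsart}

\usepackage{amsfonts, amssymb}

\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\TT{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cW{{\mathcal W}}
\def\Serre{{\mathbf S}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Lefschetz collections on toric Fano varieties]
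{Quantum spectra and Lefschetz collections on toric Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Kuznetsov and Smirnov on Lefschetz exceptional
collections and residual categories for all smooth complex toric Fano
varieties. We also show that every such variety has a full rectangular
Lefschetz exceptional collection.
\end{abstract}

\maketitle

\section{Introduction}
Dubrovin's conjecture \cite{Du} predicts that a Fano variety $X$ with
generically semisimple quantum cohomology has a full exceptional collection.
Kuznetsov and Smirnov \cite{KS1,KS2} have refined it by predicting the shape
of the collection. Suppose that $\omega_X^{-1}=\cO(m)$. The part of the
spectrum of small quantum cohomology on which $c_1(X)$ is nonzero should
account for an $\Aut(X)$-invariant \emph{rectangular Lefschetz collection},
which consists of one block of objects and its twists by
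$\cO(1),\ldots,\cO(m-1)$. The orthogonal complement of this collection, called
the \emph{residual category}, should split into completely orthogonal pieces,
one for each point of the spectrum at which $c_1(X)$ vanishes. Lefschetz
collections are the input for homological projective duality \cite{Ku1} and
for the construction of Calabi-Yau categories in \cite{Ku2}.

In this paper we prove the Kuznetsov-Smirnov conjecture for smooth toric Fano
varieties over $\CC$. There is no restriction on dimension, Picard number or
index, and the quantum spectrum may be nonreduced. The same argument, applied
at a general value of the quantum parameters, shows that if one gives up the
invariance then the residual category can always be made zero. We work on the
mirror side and use homological mirror symmetry for toric Fano varieties as a
known theorem. That theorem is proved near a tropical limit. We need instead
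the particular, possibly degenerate, potential that corresponds to the
anticanonical polarization, together with all of its symmetries.

Here is the plan of the paper. In Section \ref{sec.pot} we study the mirror
potential at infinity and show that it has an invariant Morse perturbation.
In Section \ref{sec.FS} we build a symmetric model of its Fukaya-Seidel
category and state the results from symplectic geometry that we quote.
Section \ref{sec.auto} is the heart of the argument. There we identify the
autoequivalences of $D^b(X)$ that come from the symmetries of the potential.
Thanks to the theorem of Bondal and Orlov, this can be done without tracing
the symmetries through the proof of mirror symmetry. The collections are
constructed in Section \ref{sec.main}, whose Theorem \ref{main} is our main
result. In Section \ref{sec.comp} we recall the precise statement of the
conjecture and deduce its toric case.

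The conjecture has been studied mostly for homogeneous varieties, see
\cite{KS1,KS2,BKS}. The closest earlier result in the toric case that we know
of is due to Mironov \cite{Mi}, who constructed invariant Lefschetz
collections on some powers of projective spaces. Full exceptional collections
on toric varieties exist by Kawamata \cite{Ka}, and invariant ones were found
for special families in \cite{BDM,CT}. The idea that a Lefschetz structure
should come from rotating the critical values of a mirror potential belongs to
Kuznetsov and Smirnov, who give it as the motivation for their conjecture.
That a full rotation acts as the Serre functor, up to shift and inversion, goes
back to Kontsevich and Seidel. Hanlon \cite{Ha} identified rotations of the
coefficients with twists by line bundles in a different, tropical model of the
Fukaya-Seidel category. The action of the fan automorphisms on the critical
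points of the mirror has also been used by Tao Gui to study toric cohomology as
a permutation representation.

\section{The mirror potential}\label{sec.pot}
In this section we fix the notation and prove two elementary properties of the
mirror potential.

Let $N\cong\ZZ^d$, $d\geq 1$, be a lattice with dual lattice $M$, and let $X$
be a smooth toric Fano variety with fan $\Sigma$ in $N_\RR$. We denote by
$v_1,\ldots,v_n$ the primitive generators of the rays and by $\Delta$ their
convex hull. The vertices of any proper face of $\Delta$ are part of a basis
of $N$, and the only lattice points of $\Delta$ are $0$ and the $v_i$.
We denote by $\TT=N\otimes\CC^*$ the open orbit of $X$, by $\partial X$ its
complement, and by $\Aut(\Sigma)\subset GL(N)$ the finite group of
automorphisms of the fan. We fix an integer $m\geq1$ and a line bundle
$\cO(1)$ with $\cO(m)\cong\omega_X^{-1}$.

\begin{definition}\label{setup}
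Let $Y=\Hom(N,\CC^*)$. For $a\in(\CC^*)^n$ we put $z_i=a_ix^{v_i}$ and
$$
f=z_1+\ldots+z_n\colon Y\to\CC .
$$
We treat two cases at once. In the \emph{symmetric case} all $a_i$ are equal
to $1$ and $G=\Aut(\Sigma)$. In the \emph{general case} $a$ is arbitrary and
$G$ is the trivial group.
\end{definition}

The $v_i$ generate $N$ as a semigroup, so $z=(z_1,\ldots,z_n)$ is a closed
embedding of $Y$ into $\CC^n$. We give $Y$ the induced K\"ahler metric and put
$\varphi=\sum_i|z_i|^2$. The group $G$ acts on $Y$ by permuting the $z_i$.

The sum of the toric divisors is divisible by $m$ in $\Pic X=\ZZ^n/M$. Hence
there is $u\in M$ with $u\cdot v_i\equiv1 \pmod m$ for all $i$. Multiplication
by $\zeta=\exp(2\pi{\rm i}u/m)\in Y$ multiplies every $z_i$ by
$e^{2\pi{\rm i}/m}$. It has order $m$, commutes with $G$, and satisfies
\begin{equation}\label{rot}
f(\zeta x)=e^{2\pi{\rm i}/m}f(x).
\end{equation}
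Thus the group $\Gamma=G\times\langle\zeta\rangle$ acts on $Y\subset\CC^n$ by
unitary transformations.

\begin{proposition}\label{tame}
The following statements hold, locally uniformly in $a$.
\begin{itemize}
\item[(a)] We have $|df|\geq\frac12$ outside a compact subset of $Y$.
\item[(b)] For every $R$ there is $C$ such that the restriction of $\varphi$
to a fiber $f^{-1}(t)$ with $|t|\leq R$ has no critical points with
$\varphi\geq C$.
\item[(c)] The critical points of all the functions $\varphi+K|f|^2$, $K\geq0$,
lie in one compact subset of $Y$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider a sequence of points going to infinity, with $a$ staying in a compact
set. Then $\mu=\max_i|z_i|$ tends to infinity. We pass to a subsequence along
which $z/\mu$ converges to a vector $w\neq0$, and we put $I=\{i:w_i\neq0\}$.
Since $0$ is in the interior of $\Delta$, the vectors $\log|x|/\log\mu\in M_\RR$
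are bounded. Any limit point of them is at most $1$ on all $v_i$ and equals
$1$ on the $v_i$ with $i\in I$. So the latter vectors lie on a proper face of
$\Delta$ and are linearly independent.

The tangent space to $Y$ consists of the vectors
$\big((y\cdot v_i)z_i/\mu\big)_i$ with $y\in M_\CC$. It follows that every
vector of the coordinate subspace $\CC^I$ is a limit of tangent vectors.
Applying this to a coordinate vector, we get tangent vectors $e$ with
$|e|\to1$ and $df(e)\to1$. This proves (a).

There are also tangent vectors $w'\to w$. They satisfy $df(w')-f/\mu\to0$, so
after adding multiples of $e$ that tend to zero we may assume $df(w')=f/\mu$.
Then the derivative of $|f|^2$ along $w'$ is nonnegative, while
$d\varphi(w')=2\mu(|w|^2+o(1))$ is eventually positive. This proves (c).
If $f$ is bounded along the sequence, then $f/\mu\to0$ and we may instead
arrange $df(w')=0$. This proves (b).
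\end{proof}

By part (a) the critical scheme $Z\subset Y$ of $f$ is finite. We denote by
$\ell(\xi)$ its length at a point $\xi$, which is the Milnor number of $f$ at
$\xi$. We denote by $Z^\circ$ and $Z^\times$ the sets of points of $Z$ at which
$f$ is zero and nonzero respectively. By \eqref{rot} the number
\begin{equation}\label{k}
k=\frac1m\sum_{\xi\in Z^\times}\ell(\xi)
\end{equation}
is an integer.

An invariant holomorphic function need not have an invariant Morse
perturbation. It does have one when the group acts by real representations,
see Wall \cite{Wa} and Roberts \cite{Ro}. We include a proof of the version
that we need.

\begin{proposition}\label{morse}
There is a $G$-invariant Laurent polynomial $p$ such that for all sufficiently
small $\varepsilon\neq0$ the function $f+\varepsilon p$ has only nondegenerate
critical points.
\end{proposition}

\begin{proof}
Let $V$ be the space of $G$-invariant functions on $Y$ given by polynomials in
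$z$ of degree at most $3|G|$. It contains $f$. Polynomials of this degree
interpolate arbitrary $2$-jets at $|G|$ points. By averaging, $V$ surjects onto
the space of $G_x$-invariant $2$-jets at any point $x$, where $G_x$ is the
stabilizer of $x$. In the local coordinates $x\exp(y)$, $y\in M_\CC$, the group
$G_x$ acts through its linear action on $M_\CC$. It preserves a positive
definite quadratic form on $M_\RR$, hence a nondegenerate one on $M_\CC$.

Fix a subgroup $H\subseteq G$ and let $Y_H=\{x:G_x=H\}$. If this variety is
nonempty, then it has pure dimension $\dim M_\CC^H$. At $x\in Y_H$ the
differentials of the elements of $V$ fill the space of $H$-invariant covectors,
which has the same dimension. Therefore
$$
\{(h,x)\in V\times Y_H: dh(x)=0\}
$$
is a vector bundle over $Y_H$ whose total space has dimension $\dim V$.
By the previous paragraph, the Hessian determinant is not identically zero on
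any fiber of this bundle. So its zero set has dimension less than $\dim V$.
As there are finitely many $H$, the elements of $V$ with a degenerate critical
point lie in a proper closed subvariety. It remains to take a line through $f$
that is not contained in this subvariety.
\end{proof}

\section{Fukaya-Seidel categories}\label{sec.FS}
In this section we describe the symplectic side of mirror symmetry.
We first bring $f$ to the standard form of an exact symplectic fibration.
The procedure is well known, see \cite[Section 19]{Se} and
\cite[Section 2]{Mc}. We go through it in order to check that it respects the
action of $\Gamma$.

Let $\lambda_\CC$ be the standard rotation invariant Liouville form on $\CC$,
and let $\lambda_Y$ be the restriction to $Y$ of the analogous form on $\CC^n$.
Let $D=\{|t|\leq R\}$ be a large disc with all critical values of $f$ in its
interior. Fix a compact set $Q\subset f^{-1}(D)$ which contains a neighborhood
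of $Z$. In the symmetric case we also require $Q$ to contain the compact set
\begin{equation}\label{pos}
L_+=\Hom(N,\RR_{>0})\cap f^{-1}(D).
\end{equation}

\begin{proposition}\label{model}
There are a compact $\Gamma$-invariant manifold with corners $U$, with
$Q\subset U\subset f^{-1}(D)$, and a $\Gamma$-invariant one-form $\lambda$ on
$U$ with the following properties.
\begin{itemize}
\item[(a)] The pair $(U,\lambda)$ is a Liouville domain with corners, and the
inclusion $U\subset Y$ is a homotopy equivalence.
\item[(b)] Near $Q$ we have $\lambda=\lambda_Y+Kf^*\lambda_\CC$ for a constant
$K>0$. In particular, $d\lambda$ is a K\"ahler form there.
\item[(c)] The fibers of $f\colon U\to D$ are symplectic away from $Z$. Near
the boundaries of the fibers, $(U,\lambda,f)$ is a product with
$(D,K\lambda_\CC)$.
\end{itemize}
\end{proposition}

\begin{proof}
Use the connection given by the orthogonal complements to the fibers of $f$.
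By Proposition \ref{tame}(a), outside a compact set the horizontal lift of a
unit vector has length at most $2$. So for large $C$, parallel transport along
the radii of $D$ defines an open embedding
$$
\Psi\colon\{x\in f^{-1}(0):\varphi(x)>C\}\times D\to f^{-1}(D)
$$
whose image has compact complement and stays away from $Q$.
It is $\Gamma$-equivariant, with $\zeta$ rotating $D$. Let $h(x,t)$ be the
integral of $\lambda_Y$ over the lift of the segment $[0,t]$ that starts at
$x$. By Cartan's formula,
$$
\Psi^*\lambda_Y=\lambda_0+dh+\kappa,
$$
where $\lambda_0$ is the restriction of $\lambda_Y$ to $f^{-1}(0)$ and $\kappa$
vanishes on the fibers. Both $h$ and $\kappa$ are $\Gamma$-invariant.

Let $\beta$ be a smooth function of $\varphi(x)$ which is $1$ for
$\varphi(x)\leq C+1$ and $0$ for $\varphi(x)\geq C+2$. Define $\lambda'$ to be
$\lambda_0+d(\beta h)+\beta\kappa$ on the image of $\Psi$ and $\lambda_Y$
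elsewhere. The forms $d\lambda'$ and $d\lambda_Y$ have the same restrictions to
the fibers. Let $U$ be the complement of $\Psi(\{\varphi>C+3\}\times D)$ in
$f^{-1}(D)$, and let $\lambda=\lambda'+Kf^*\lambda_\CC$. Then (b) and (c) hold.

The form $d\lambda$ is K\"ahler near $Z$. On the rest of $U$ the map $f$ is a
submersion with symplectic fibers, so by compactness $d\lambda$ is symplectic
for large $K$. For large $K$ the Liouville vector field also points outwards
along $f^{-1}(\partial D)$. It points outwards along the rest of the boundary
by (c) and Proposition \ref{tame}(b). Finally, parallel transport retracts $Y$
onto $f^{-1}(D)$, and by Proposition \ref{tame}(b) the part of $f^{-1}(D)$ that
we removed is a collar.
\end{proof}

For $\theta\in\RR$ let $F_\theta\subset\partial U$ be the fiber over
$Re^{{\rm i}\theta}$. Then $(U,F_\theta)$ is the Liouville pair associated to
the Landau-Ginzburg model $(Y,f)$. By Proposition \ref{tame}, no critical
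points of the Stein functions involved escape to infinity when the choices or
the coefficients $a$ vary. So up to deformation the pair depends on neither,
$F_\theta$ is Weinstein, and the completion $\widehat U$ of $U$ is the Stein
manifold $Y$, that is, the cotangent bundle of a real $d$-torus.

\begin{definition}
The \emph{Fukaya-Seidel category} $\cW_\theta$ is the triangulated category of
perfect modules over the partially wrapped Fukaya category of $\widehat U$ with
stop $F_\theta$, in the sense of \cite{GPS1,GPS2}. We denote by $\cW$ the same
category without a stop, and by $q\colon\cW_\theta\to\cW$ the functor that
removes the stop. The coefficients are in $\CC$, and the $\ZZ$-grading is
given by the square of the translation invariant holomorphic volume form on $Y$.
\end{definition}

The group $\Gamma$ preserves $\lambda$ and the grading. So $G$ acts on each
$\cW_\theta$, the element $\zeta$ gives equivalences
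$\cW_\theta\to\cW_{\theta+2\pi/m}$, and $q$ intertwines these with the action of
$\Gamma$ on $\cW$.

\begin{definition}
A \emph{radial disc of angle $\alpha$} is an embedded Lagrangian disc
$L\subset U$ such that $L\cap\partial U=\partial L$ lies in the interior of
$F_\alpha$, and near $\partial L$ the map $f$ fibers $L$ over the ray of
argument $\alpha$.

A \emph{Morsification} is a smooth map $\tilde f\colon U\to D$ which equals $f$
outside a small neighborhood of $Z$, is holomorphic with nondegenerate Hessian
near each of its critical points, and has symplectic fibers elsewhere.
A \emph{vanishing path} is an embedded path from a critical value of $\tilde f$
to $\partial D$ which avoids the other critical values and is radial near its
end.
\end{definition}

A Morsification is an exact Lefschetz fibration. A vanishing path determines
one Lefschetz thimble for each critical point over its starting point. These
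thimbles are pairwise disjoint radial discs. A radial disc whose angle is
different from $\theta$ modulo $2\pi$ defines an object of $\cW_\theta$, unique
up to shift. This object does not change under isotopies through such discs.
We write $L\sim L'$ for objects that are isomorphic up to shift.

We will use three standard properties of these categories, all due in this
setting to Ganatra, Pardon and Shende.

\smallskip
\noindent{\bf (W1) Moving the stop} \cite[Theorem 1.4]{GPS2}.
\emph{For real $\theta,\theta'$ there are equivalences
$P_{\theta',\theta}\colon\cW_\theta\to\cW_{\theta'}$ with
$P_{\theta'',\theta'}P_{\theta',\theta}\cong P_{\theta'',\theta}$. They commute
with $q$ and with the action of $\Gamma$. If the angle of a radial disc $L$
does not lie, modulo $2\pi$, in the closed interval between $\theta$ and
$\theta'$, then $P_{\theta',\theta}L\sim L$.}

Indeed, for a short closed interval $I$ the category with the thick stop
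$\bigcup_{\theta\in I}F_\theta$ maps by an equivalence to every $\cW_\theta$ with
$\theta\in I$. The functors $P$ are compositions of these equivalences and
their inverses.

\smallskip
\noindent{\bf (W2) Vanishing.}
\emph{Let $L$ and $L'$ be disjoint radial discs of angles $\alpha$ and $\alpha'$,
where $\theta<\alpha\leq\alpha'<\theta+2\pi$. Then $\Hom^\bullet(L',L)=0$ in
$\cW_\theta$.}

Our convention is that wrapping increases the angle. Dragging the end of $L'$
counterclockwise towards the stop is a cofinal wrapping by
\cite[Lemma 3.29]{GPS1}, and it creates no intersection points with $L$.

\smallskip
\noindent{\bf (W3) Generation} \cite[Corollary 1.17]{GPS2}.
\emph{Choose pairwise disjoint vanishing paths, one for each critical value of
a Morsification, none of which ends at $Re^{{\rm i}\theta}$. Their thimbles,
listed in order of nondecreasing angle in $(\theta,\theta+2\pi)$, form a full
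exceptional collection in $\cW_\theta$.}

We allow several critical points in one fiber. This reduces to the usual case
by adding small constants to $\tilde f$ near the critical points.

\smallskip
Finally, we need homological mirror symmetry. Following the work of Abouzaid
\cite{Ab} and of Fang, Liu, Treumann and Zaslow \cite{FLTZ}, it was established
in the form below by combining the results of Kuwagaki \cite{Kuw}, of Gammage
and Shende \cite{GS}, of Zhou \cite{Zh} and of Ganatra, Pardon and Shende
\cite{GPS3}. Note that every Laurent polynomial with Newton polytope $\Delta$
differs by a constant from one of our potentials $f$.

\begin{theorem}\label{hms}
{\rm (\cite[Theorem 1.0.1]{GS}, \cite[Corollary 6.16]{GPS3}, \cite{Kuw,Zh})}
There is an exact $\CC$-linear equivalence $\Phi\colon\cW_\theta\to D^b(X)$.
It identifies $q$ with the restriction functor $D^b(X)\to D^b(\TT)$, where
$\cW$ is identified with the category $D^b(\TT)$ of perfect modules over
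$\CC[H_1(Y,\ZZ)]=\CC[M]$ in the usual way.
\end{theorem}

We only use two features of the last identification. The zero section of the
cotangent bundle corresponds to a skyscraper sheaf, up to shift. Twisting by a
rank one local system $\eta\in H^1(Y,\CC^*)=\TT$ corresponds to translation by
$\eta^{\pm1}$, where the sign is a matter of convention. We do not assume that
$\Phi$ is equivariant.

\section{Autoequivalences}\label{sec.auto}
We now find out what the symmetries of $f$ do to $D^b(X)$. Fix an angle
$\theta_0\notin2\pi\ZZ$ which is not the argument of a nonzero critical value of
$f$, and an equivalence $\Phi\colon\cW_{\theta_0}\to D^b(X)$ as in Theorem
\ref{hms}. By the \emph{rank} of an object $L$ of any $\cW_\theta$ we mean the
rank of $qL\in D^b(\TT)$.

\begin{definition}
The \emph{rotation} is the autoequivalence
$\rho_\theta=P_{\theta,\theta+2\pi/m}\circ\zeta$ of $\cW_\theta$.
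We write $\rho=\rho_{\theta_0}$.
\end{definition}

From (W1) and $\zeta^m=1$ we get
\begin{equation}\label{rho}
\rho_\theta^m\cong P_{\theta,\theta+2\pi},\qquad
P_{\theta',\theta}\,\rho_\theta\cong\rho_{\theta'}P_{\theta',\theta}.
\end{equation}

We recall three facts about $X$. By Bondal and Orlov \cite{BO}, every exact
$\CC$-linear autoequivalence of the derived category of a Fano variety has the
form $\phi_*(-)\otimes\cL[j]$ for an automorphism $\phi$, a line bundle $\cL$ and
an integer $j$. By a theorem of Demazure, see \cite{Co}, we have
$\Aut(X)=\Aut^0(X)\cdot\Aut(\Sigma)$, where $\Aut^0(X)$ is the identity
component. Lastly, an exceptional object $E$ has no deformations, so
$\phi_*E\cong E$ for all $\phi\in\Aut^0(X)$. This applies in particular to line
bundles and to $\phi\in\TT$.

\begin{lemma}\label{std}
Let $\sigma$ be the rotation $\rho$ or an element $g\in G$, and write
$$
\Phi\,\sigma\,\Phi^{-1}\cong\phi_{\sigma*}(-)\otimes\cL_\sigma[j_\sigma].
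$$
Then $\phi_\rho\in\TT$ and $\phi_g\in\TT\cdot g$.
\end{lemma}

\begin{proof}
Put $\gamma=\zeta$ if $\sigma=\rho$, and $\gamma=g$ if $\sigma=g$. By (W1) we
have $q\sigma\cong\gamma q$. So $\sigma$ preserves the kernel of $q$, which
corresponds to the complexes supported on $\partial X$. Hence $\phi_\sigma$
preserves $\TT$. Moreover, the autoequivalence $\gamma$ of $\cW=D^b(\TT)$ sends
the skyscraper sheaf of a point $t$ to a shift of the skyscraper sheaf of
$\phi_\sigma(t)$.

The symplectomorphism $\gamma$ intertwines the twist by a local system $\eta$
with the twist by $\gamma_*\eta$. Applying this to skyscraper sheaves, we get
$$
\phi_\sigma(\eta t)=\gamma_*(\eta)\,\phi_\sigma(t)
\quad\text{for all }\eta,t\in\TT.
$$
The translation $\zeta$ acts trivially on $H^1(Y,\CC^*)=\TT$, and $g$ acts on it
in the standard way. Now take $t=1$.
\end{proof}

\begin{proposition}\label{twist}
For every exceptional object $L$ of $\cW_{\theta_0}$ we have
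$$
\Phi(\rho L)\sim\Phi(L)\otimes\cO(1).
$$
\end{proposition}

\begin{proof}
By Lemma \ref{std} we have $\Phi(\rho L)\sim\Phi(L)\otimes\cL_\rho$ for
exceptional $L$. Since $\Pic X$ has no torsion, it suffices to show that
$\cN=\cL_\rho^m\otimes\omega_X$ is torsion. We denote Serre functors by $\Serre$.
For exceptional $L$ we have
\begin{equation}\label{N}
\Phi(\Serre\rho^mL)\sim\Phi(L)\otimes\cN.
\end{equation}

Choose any Morsification and any system of paths as in (W3). The thimbles
generate the Fukaya-Seidel category, so at least one of them has nonzero rank.
Call it $B$, and let $\alpha$ be its angle. Let $\cB$ be the set of thimbles
over the same path as $B$, and let $\cC$ be the set of all other thimbles.
Take $\delta>0$ so small that no other path has angle in
$[\alpha-\delta,\alpha+\delta]$. By (W3) we have semiorthogonal decompositions
$$
\cW_{\alpha-\delta}=\langle\cB,\cC\rangle,\qquad
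\cW_{\alpha+\delta}=\langle\cC,\cB\rangle.
$$
By Serre duality, the first of them gives
$\cW_{\alpha-\delta}=\langle\cC,\Serre^{-1}\cB\rangle$.

We use \eqref{rho} to write
$$
\rho_{\alpha-\delta}^m\cong
P_{\alpha-\delta,\alpha+\delta}\circ P_{\alpha+\delta,\alpha-\delta+2\pi}.
$$
By (W1), the factor on the right takes each disc of $\cB$ to itself. The factor
on the left takes each disc of $\cC$ to itself, so it takes
$\langle\cB\rangle={}^\perp\cC\subset\cW_{\alpha+\delta}$ to
${}^\perp\cC=\langle\Serre^{-1}\cB\rangle\subset\cW_{\alpha-\delta}$.
We conclude that $\Serre\rho_{\alpha-\delta}^m$ preserves $\langle\cB\rangle$.

The objects of $\cB$ are exceptional and, by (W2), completely orthogonal. Thus
they are the only indecomposable objects of $\langle\cB\rangle$ up to shift, and
$\Serre\rho_{\alpha-\delta}^m$ permutes them up to shift. So
$(\Serre\rho_{\alpha-\delta}^m)^jB\sim B$ for some $j\geq1$.

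Now let $E=\Phi(P_{\theta_0,\alpha-\delta}B)$. It is an exceptional object of
nonzero rank. By \eqref{rho} and \eqref{N} we have $E\otimes\cN^j\sim E$.
The shift is zero, because both sides have cohomology sheaves in the same
degrees. Taking determinants, we see that $\cN^{j\,{\rm rk}E}$ is trivial.
\end{proof}

We are free to compose $\Phi$ with the twist by a line bundle. This affects
neither Theorem \ref{hms} nor the statements proved so far.

\begin{proposition}\label{equiv}
In the symmetric case $\Phi$ can be chosen so that
$$
\phi_*\Phi(L)\sim\Phi(gL)
$$
for all $g\in G$, all $\phi\in\Aut^0(X)\cdot g$ and all exceptional objects $L$ of
$\cW_{\theta_0}$.
\end{proposition}

\begin{proof}
In view of Lemma \ref{std}, we only need to make all $\cL_g$ trivial.
Consider the set $L_+$ of \eqref{pos}. In logarithmic coordinates $f$ is a
proper strictly convex function on $\Hom(N,\RR_{>0})$, so $L_+$ is a disc.
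The form $\lambda$ vanishes on it by Proposition \ref{model}(b), since all $z_i$
are real there. Thus $L_+$ is a $G$-invariant radial disc of angle $0$.

The zero section of $\widehat U$ corresponds to a skyscraper sheaf. Therefore
the rank of $L_+$ equals, up to sign, the Euler characteristic of its Floer
cohomology with the zero section. Up to sign this is the intersection number of
$L_+$ with a generator of $H_d(U,\ZZ)=H_d(Y,\ZZ)$. Now $L_+$ is the part of
$\Hom(N,\RR_{>0})$ that lies in $U$, and $\Hom(N,\RR_{>0})$ meets the compact
torus $\Hom(N,S^1)$ transversally in one point. So $E_+=\Phi(L_+)$ has rank
$\pm1$.

We may therefore twist $\Phi$ by a line bundle so that $\det E_+$ is trivial.
From $gL_+=L_+$ we get $\phi_{g*}E_+\otimes\cL_g\sim E_+$, and taking
determinants shows that $\cL_g$ is trivial.
\end{proof}

\section{Lefschetz collections}\label{sec.main}
We keep the notation of the previous sections. In the symmetric case we choose
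$\Phi$ as in Proposition \ref{equiv}.

We first recall the definitions from \cite{KS1}. A \emph{rectangular Lefschetz
collection} is an exceptional collection of the form
\begin{equation}\label{lef}
E_1,\ldots,E_k;\ E_1(1),\ldots,E_k(1);\ \ldots;\ E_1(m-1),\ldots,E_k(m-1).
\end{equation}
With $\cA=\langle E_1,\ldots,E_k\rangle$, its \emph{residual category} $\cR$ is
defined by the semiorthogonal decomposition
$$
D^b(X)=\langle\cR,\cA,\cA(1),\ldots,\cA(m-1)\rangle.
$$
Let ${\mathbb L}_\cA$ be the left mutation through $\cA$, that is, the left
adjoint to the inclusion of $\cA^\perp$. By \cite[Theorem 2.8]{KS1}, the functor
$\tau={\mathbb L}_\cA(-\otimes\cO(1))$ is an autoequivalence of $\cR$, and
$\tau^m\cong\Serre_\cR^{-1}[d]$. It is called the \emph{induced polarization}.

\begin{theorem}\label{main}
Let $X$ be a smooth toric Fano variety with $\omega_X^{-1}\cong\cO(m)$, let $f$
be as in Definition \ref{setup}, and let $k$ be given by \eqref{k}. Then
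$D^b(X)$ has a rectangular Lefschetz collection \eqref{lef} with the following
properties.
\begin{itemize}
\item[(a)] The residual category is a completely orthogonal sum
$\cR=\bigoplus_{\xi\in Z^\circ}\cR_\xi$, and $\cR_\xi$ is generated by an
exceptional collection of length $\ell(\xi)$.
\item[(b)] We have $\tau(\cR_\xi)=\cR_{\zeta\xi}$ for all $\xi\in Z^\circ$.
\item[(c)] In the symmetric case every automorphism $\phi$ of $X$ permutes the
isomorphism classes of $E_1,\ldots,E_k$. If $\phi\in\Aut^0(X)\cdot g$, then
$\phi_*\cR_\xi=\cR_{g\xi}$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1. The Morsification.}
Choose $0<\delta_0<2\pi/m$ so that no nonzero critical value of $f$ has argument
in $[\theta_0,\theta_0+\delta_0]$. Consider the sector
$$
S=\{t\in D\setminus\{0\}:\theta_0+\delta_0<\arg t<\theta_0+2\pi/m\}.
$$
By \eqref{rot}, every orbit of $\langle\zeta\rangle$ in $Z^\times$ has $m$
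points, and exactly one of them lies over $S$.

For $\xi\in Z$ let $\Omega'_\xi\subset\Omega_\xi$ be small concentric open balls
around $\xi$ in the metric of $Y$. We take their two radii distinct and
independent of $\xi$, so that $\Gamma$ permutes the balls. We assume that the
closures of the $\Omega_\xi$ are disjoint and lie in the interior of $Q$.
The function $f$ has no critical points on the compact shells
$\overline\Omega_\xi\setminus\Omega'_\xi$, so symplectic parallel transport has
bounded speed there. We can therefore choose $r>0$ with the following property:
\begin{itemize}
\item[$(*)$] a horizontal lift of a path of length at most $2r$ cannot cross any
of these shells.
\end{itemize}
We also require that the closed discs $D_c$ of radius $r$, where $c$ runs over
zero and the critical values of $f$, are disjoint and lie in the interior of
$D$, and that $D_c\subset S$ for $c\in S$.

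Let $\chi$ be a $\Gamma$-invariant smooth function which equals $1$ near $Z$ and
is supported in the union of the sets
$\Omega'_\xi\cap\{|f-f(\xi)|<r/4\}$. Take $p$ from Proposition \ref{morse}.
We put
$$
\tilde f=f+\varepsilon\chi p\quad\text{on }\Omega_\xi,
\text{ if }f(\xi)=0\text{ or }f(\xi)\in S.
$$
We extend $\tilde f$ to the other balls by the rule
$\tilde f(\zeta^jx)=e^{2\pi{\rm i}j/m}\tilde f(x)$, applied to $x\in\Omega_\xi$ with
$f(\xi)\in S$. Outside the balls we put $\tilde f=f$.

For small $\varepsilon\neq0$ this is a Morsification. Indeed, on a fixed
neighborhood of $Z$ it is holomorphic with nondegenerate critical points.
On the compact complement of that neighborhood it is a submersion with
symplectic fibers, since this condition is open. By conservation of the Milnor
number, $\tilde f$ has exactly $\ell(\xi)$ critical points in $\Omega'_\xi$.
We may assume $|\tilde f-f|<r/4$. Then $\tilde f^{-1}(D_c)=f^{-1}(D_c)$, and all
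critical values of $\tilde f$ are within $r/2$ of those of $f$.
The map $\tilde f$ is $G$-invariant everywhere, and it satisfies \eqref{rot}
outside $f^{-1}(D_0)$. We do not claim that it satisfies \eqref{rot} over $D_0$.

\emph{Step 2. The thimbles.}
Join the critical values of $\tilde f$ that lie in $S\setminus D_0$ to
$\partial D$ by pairwise disjoint vanishing paths inside $S\setminus D_0$.
Let $L_1,\ldots,L_k$ be their thimbles, in order of nondecreasing angle.
For $0\leq j\leq m-1$ the discs $\zeta^jL_i$ are the thimbles of $\tilde f$ over
the rotated paths. For $1\leq j\leq m-1$ their angles lie in
$(\theta_0+2\pi/m,\theta_0+2\pi)$, so (W1) gives
\begin{equation}\label{shift}
\rho(\zeta^{j-1}L_i)\sim\zeta^jL_i .
\end{equation}

Next, choose $0<\delta<\delta_0$ so that the point
$b=re^{{\rm i}(\theta_0+\delta)}$ is not collinear with any two critical values of
$\tilde f$ in $D_0$. Join each of these values to $b$ by a segment and continue
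along the ray from $b$ to $\partial D$. We smooth the corners inside $D_0$,
keeping the parts of the paths in $D_0$ shorter than $2r$ and disjoint except
at $b$. For $\xi\in Z^\circ$ let ${\mathcal K}_\xi$ be the set of the $\ell(\xi)$
thimbles over these paths whose critical points lie in $\Omega'_\xi$.
By $(*)$ we have
\begin{equation}\label{conf}
L\cap f^{-1}(D_0)\subset\Omega_\xi\quad\text{for all }L\in{\mathcal K}_\xi .
\end{equation}

A small isotopy separates the paths that run together along the ray, and it
does not change the corresponding objects. So by (W3) the thimbles of all the
${\mathcal K}_\xi$, in a suitable order, followed by
$$
L_1,\ldots,L_k;\ \zeta L_1,\ldots,\zeta L_k;\ \ldots;\
\zeta^{m-1}L_1,\ldots,\zeta^{m-1}L_k,
$$
form a full exceptional collection in $\cW_{\theta_0}$. We define
$$
E_i=\Phi(L_i),\qquad\cR_\xi=\Phi\langle{\mathcal K}_\xi\rangle .
$$
By \eqref{shift} and Proposition \ref{twist} we have
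$\Phi(\zeta^jL_i)\sim E_i(j)$. Hence \eqref{lef} is an exceptional collection,
and its residual category is generated by the $\cR_\xi$.

\emph{Step 3. Proof of {\rm(a)}.}
Let $L\in{\mathcal K}_\xi$ and $L'\in{\mathcal K}_{\xi'}$ with $\xi\neq\xi'$.
By \eqref{conf} these discs are disjoint over $D_0$, and in particular over $b$.
Outside $D_0$ they are obtained from their fibers over $b$ by parallel transport
along the same ray, so they are disjoint there as well. They have the same
angle. Thus (W2) applies in both directions, and $L$ and $L'$ are completely
orthogonal.

\emph{Step 4. Proof of {\rm(b)}.}
If $m=1$, then $\zeta=1$ and $\tau\cong\Serre_\cR^{-1}[d]$ preserves every
orthogonal summand of $\cR$. Assume $m\geq2$, and let $L\in{\mathcal K}_\xi$.
The disc $\zeta L$ need not be a thimble of $\tilde f$, but it is a radial disc
of angle $\theta_0+\delta+2\pi/m<\theta_0+2\pi$. By (W1) we have
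$\rho L\sim\zeta L$, so $\Phi(\zeta L)\sim\Phi(L)(1)$ by Proposition \ref{twist}.

Let $L'\in{\mathcal K}_{\xi'}$ with $\xi'\neq\zeta\xi$. Over $D_0$ the discs
$\zeta L$ and $L'$ lie in the disjoint balls $\Omega_{\zeta\xi}$ and
$\Omega_{\xi'}$. Outside $D_0$ they lie over different rays. So they are
disjoint, and $\zeta L$ has the larger angle. Since $\Phi(L')\in\cA^\perp$,
adjunction and (W2) give
$$
\Hom^\bullet(\tau\Phi(L),\Phi(L'))=\Hom^\bullet(\Phi(L)(1),\Phi(L'))=0 .
$$
By (a) this means that $\tau\Phi(L)\in\cR_{\zeta\xi}$. Thus
$\tau(\cR_\xi)\subseteq\cR_{\zeta\xi}$ for all $\xi$. These inclusions are
equalities because $\tau$ is an autoequivalence of the direct sum.

\emph{Step 5. Proof of {\rm(c)}.}
An element $g\in G$ preserves $\lambda$ and $\tilde f$. So it takes the thimble of
a critical point $x$ to the thimble of $gx$ over the same path. Therefore it
permutes $L_1,\ldots,L_k$ and takes ${\mathcal K}_\xi$ to ${\mathcal K}_{g\xi}$.
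Proposition \ref{equiv} now gives (c), except that the $E_i$ are only permuted
up to shift. However, $\phi_*E_i\cong E_i[j]$ forces $j=0$. So we may pick one
$E_i$ in each orbit and replace the other objects of the orbit by its images
under automorphisms. This changes them only by shifts and completes the proof.
\end{proof}

\begin{corollary}\label{rect}
Let $X$ be a smooth toric Fano variety with $\omega_X^{-1}\cong\cO(m)$. Then
$D^b(X)$ has a full rectangular Lefschetz collection \eqref{lef}.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, it is enough to find $a$ for which $Z^\circ$ is empty.
A point $x$ lies in $Z^\circ$ if and only if $\sum_ia_ix^{v_i}(1,v_i)=0$.
The vectors $(1,v_i)$ span a space of dimension $d+1$, so for a fixed $x$ these
are $d+1$ independent linear conditions on $a$. Since $\dim Y=d$, a general $a$
satisfies them for no $x$.
\end{proof}

\section{Connection to the conjecture of Kuznetsov and Smirnov}\label{sec.comp}
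It remains to restate Theorem \ref{main} in terms of quantum cohomology.

Let $X$ be a Fano variety of index $m$. Let $QH_{\rm can}(X)$ be its small
quantum cohomology ring with all quantum parameters set to $1$. The
\emph{quantum spectrum} is the finite scheme $QS_X=\Spec QH_{\rm can}(X)$.
The ring is graded by $\ZZ/m$, so the group $\mu_m$ of $m$-th roots of unity acts
on $QS_X$. The spectrum is the disjoint union of $QS_X^\times$, where the function
$c_1(X)$ is invertible, and $QS_X^\circ$, where it is nilpotent.

\begin{conjecture}\label{ks}{\rm\cite[Conjecture 1.3]{KS2}}
Assume that the big quantum cohomology of $X$ is generically semisimple.
\begin{itemize}
\item[(1)] There is an $\Aut(X)$-invariant exceptional collection
$E_1,\ldots,E_k$ which extends to a rectangular Lefschetz collection
\eqref{lef}, where $mk$ is the length of $QS_X^\times$.
\item[(2)] Its residual category has a completely orthogonal
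$\Aut(X)$-invariant decomposition $\cR=\bigoplus_\xi\cR_\xi$, indexed by the
closed points of $QS_X^\circ$. Each $\cR_\xi$ is generated by an exceptional
collection whose length is the length of $QS_X^\circ$ at $\xi$.
\item[(3)] The induced polarization permutes the $\cR_\xi$ in the same way as a
generator of $\mu_m$ permutes the points $\xi$.
\end{itemize}
\end{conjecture}

\begin{theorem}
Conjecture \ref{ks} holds for every smooth complex toric Fano variety.
\end{theorem}

\begin{proof}
Take $a_i=1$ for all $i$. By the description of toric quantum cohomology due to
Batyrev \cite{Ba} and Givental \cite{Gi}, the ring $QH_{\rm can}(X)$ is
isomorphic to the ring of functions on the critical scheme $Z$, and the class of
the $i$-th toric divisor corresponds to $z_i$. Under this isomorphism $c_1(X)$
becomes $f$. The toric divisors have degree one, so a generator of $\mu_m$ acts
as $\zeta$. Thus the closed points of $QS_X^\circ$ and $QS_X^\times$ are the points
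of $Z^\circ$ and $Z^\times$, with the same lengths. All three assertions now
follow from the symmetric case of Theorem \ref{main}.
\end{proof}

\begin{remark}
Nonreduced points of $QS_X^\circ$ do occur. Ostrover and Tyomkin \cite{OT}
considered the toric Fano fourfold with potential
$$
x_1+x_2+x_3+x_4+\frac{x_4}{x_1}+\frac{x_4}{x_2}+\frac{x_2}{x_4}
+\frac1{x_2}+\frac1{x_4}+\frac1{x_3x_4}.
$$
It has a degenerate critical point $(-1,-1,-1,1)$ with critical value $-6$.
The potential of $\PP^5$ has critical value $6$. So for the product of these two
varieties some $\cR_\xi$ has length greater than one.
\end{remark}

\begin{remark}
The collection of Corollary \ref{rect} cannot always be chosen invariant.
On $\PP^1\times\PP^1$ the interchange of the factors has a one-dimensional
$(-1)$-eigenspace on $K_0\otimes\CC$, whereas an invariant full rectangular
collection with $m=2$ would make this dimension even.
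\end{remark}

\begin{remark}
Corollary \ref{rect} verifies the hypothesis of the main theorem of \cite{Ku2}
for all smooth toric Fano varieties. Consequently, for a smooth divisor in the
linear system $|\cO(e)|$ with $1\leq e<m$, the orthogonal complement to the
restrictions of $\cA,\ldots,\cA(m-e-1)$ is a fractional Calabi-Yau category.
\end{remark}

\begin{remark}
Our objects are complexes, and the proof does not describe them explicitly.
By the examples of Efimov \cite{Ef}, a toric Fano variety need not have a full
exceptional collection of line bundles. We do not know whether the $E_i$ can
always be chosen to be vector bundles.
\end{remark}

\end{document}
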